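\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Cylindrical tangent cones]{Uniqueness and spectral quantization for cylindrical tangent cones over quadratic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary integral varifolds that have a multiplicity one tangent cone $C\times\R^k$, where $C$ is an area-minimizing quadratic hypercone. We prove that the tangent cone is unique, both at a point and at infinity, for every such $C$ and every $k\ge1$. For the two cones in $\R^8$, one of which is the Simons cone, the cylinder is not integrable, and uniqueness was known for $k=1$ and area-minimizing hypersurfaces, by work of Sz\'ekelyhidi and of Firester--Tsiamis--Wang. We also determine the rate of convergence at a point. It is either bounded by a power of the scale $\rho$ or comparable to $|\log\rho|^{-3}$, and in the second case the norm of the leading term is quantized. Finally, we show that $C\times\R^k$ is rigid among minimal cones, and that the points with this tangent cone lie locally on a $C^1$ submanifold of dimension $k$.
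\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$, for instance an area-minimizing hypersurface, and let $0\in\spt M$. By the monotonicity formula, the dilations $\rho^{-1}M$ converge along subsequences $\rho\to0$ to minimal cones, the tangent cones of $M$ at $0$. A basic open problem in the regularity theory is whether the limit can depend on the subsequence.

Uniqueness is known if one tangent cone has multiplicity one and an isolated singularity, by Allard--Almgren \cite{AA} in the integrable case and by Simon \cite{Sim83} in general. The next case is that of a cylinder $C\times\R^k$ over such a cone, and the most important cross-sections are the quadratic cones
\[
C_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:\ q|x'|^2=p|x''|^2\},\qquad p,q\ge1 .
\]
They are area-minimizing precisely when
\begin{equation}\label{pq}
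p+q\ge7\qquad\text{or}\qquad (p,q)\in\{(3,3),(2,4),(4,2)\},
\end{equation}
see \cite{BDG,Law} and the references there. The Simons cone $C_{3,3}$ and the cone $C_{2,4}$ are the only known singular minimizing hypercones in $\R^8$. Their cylinders are therefore the known models for the top stratum of the singular set, in every dimension.

Simon proved uniqueness for cylinders under an integrability condition and a hypothesis excluding gaps in the singular set \cite{Sim93}. In \cite{Sim94} he removed the second hypothesis for a class of cylinders that includes $C_{p,q}\times\R$ with $p+q\ge7$. For $p+q=6$ integrability fails, because $C_{p,q}\times\R$ carries the Jacobi field $y^3|x|^{-2}-y$. Sz\'ekelyhidi \cite{Sze} overcame this for area-minimizing hypersurfaces with tangent cone $C_{3,3}\times\R$, and Firester--Tsiamis--Wang \cite{FTW} treated $C_{2,4}\times\R$. For related results on tangent flows see \cite{FH}. To our knowledge, the case $p+q=6$, $k\ge2$ has remained open, already for $C_{3,3}\times\R^2\subset\R^{10}$.

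Sz\'ekelyhidi's proof compares $M$ with approximate solutions, made by gluing leaves of the Hardt--Simon foliation into the two singular points of the link. For $k\ge2$ the link is singular along a sphere $S^{k-1}$, and the scale of the leaf to be inserted is prescribed by a cubic form. Every cubic form vanishes somewhere on $S^{k-1}$, so this gluing degenerates.

We do not construct approximate solutions. Instead we use the idea behind the spectral quantization theorem of Du--Zhu \cite{DZ} for ancient mean curvature flows, see also \cite{DH}. One shows that the neutral mode either dominates or is irrelevant, derives a closed finite-dimensional equation for it, and reads off the asymptotics from that equation. Three ingredients make this possible for minimal hypersurfaces:
\begin{itemize}
\item a matching theorem, which identifies $M$ near each point of the axis with a single leaf;
\item an evolution expansion, whose leading term is a flux concentrated on the axis;
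\item a Merle--Zaag type alternative \cite{MZ}, in which the cone may rotate from scale to scale.
\end{itemize}

\subsection{Main results}
Throughout, $C=C_{p,q}$ satisfies \eqref{pq}, $k\ge1$, and
\[
\bC=C\times\R^k,\qquad N=\dim C=p+q+1,\qquad n=N+k .
\]
We write points of $\R^{n+1}$ as $X=(x,y)\in\R^{N+1}\times\R^k$, put $r=|x|$, and call $\{r=0\}$ the axis. As a varifold, $\bC$ always has multiplicity one.

\begin{theorem}[uniqueness theorem]\label{unique}
Let $M$ be a stationary integral $n$-varifold in a neighborhood of $0\in\R^{n+1}$. If $\bC$ is a tangent cone of $M$ at $0$, then it is the only one. The same holds for tangent cones at infinity of stationary integral $n$-varifolds in $\R^{n+1}$.
\end{theorem}

No stability or minimizing property of $M$ is assumed. The theorem applies in particular to area-minimizing boundaries and to entire minimal graphs, whose tangent cones automatically have multiplicity one. Its main content is the case $p+q=6$.

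To describe the convergence, let $a$ be the smaller root of $a^2-(N-2)a+N-1=0$. Thus $a=2$ if $p+q=6$, and $1<a<2$ otherwise. Set
\[
\mathcal E(\rho)=\sup\{r^a\dist(X,\bC):X\in\spt(\rho^{-1}M)\cap B_1\},
\]
and let $u_\rho$ be the function whose normal graph over $\bC$ describes $\rho^{-1}M$ away from the axis. If $p+q=6$, every cubic form $P$ on $\R^k$ gives a Jacobi field
\[
J_P=r^{-2}P(y)-\tfrac16\Delta P(y).
\]
With $\Sigma=C\cap\partial B_1$, we define an inner product and an energy on cubic forms by
\begin{equation}\label{defE}
\langle P,Q\rangle=\frac1{|\Sigma|}\int_{\bC\cap\partial B_1}J_PJ_Q,\qquad
E(P)=\frac{3\beta}{14(k+7)}\int_{S^{k-1}}|P|^{7/3}.
\end{equation}
Here $\beta>0$ is a constant determined by the Hardt--Simon foliation, see \eqref{beta}.

\begin{theorem}[spectral quantization theorem]\label{quant}
There is $\gamma=\gamma(p,q)>0$ such that, if $\bC$ is a tangent cone of $M$ at $0$, then exactly one of the following holds as $\rho\to0$.
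\begin{itemize}
\item Power decay: $\mathcal E(\rho)=O(\rho^\gamma)$.
\item Dominant neutral mode: $p+q=6$, and $\mathcal E(\rho)$ is comparable to $|\log\rho|^{-3}$. Every sequence $\rho_i\to0$ has a subsequence along which
\[
|\log\rho_i|^3\,u_{\rho_i}\to J_Q,\qquad\text{where}\quad \nabla E(Q)=3Q,\quad Q\neq0,
\]
smoothly on compact sets away from the axis. The norm $|Q|$ is independent of the sequence and belongs to a finite set depending only on $p,q,k$. If $k=1$, then $|\log\rho|^3u_\rho$ converges to one of the two functions $\pm(3\pi/4\beta)^3(y^3r^{-2}-y)$.
\end{itemize}
If $\bC$ is a tangent cone of $M$ at infinity, then always $\mathcal E(\rho)=O(\rho^{-\gamma})$ as $\rho\to\infty$.
\end{theorem}

We do not construct examples of the second alternative, and for $k\ge2$ we do not classify the solutions $Q$. The proof also gives the following two results.

\begin{theorem}[rigidity]\label{rigid}
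Every stationary integral cone that is sufficiently close to $\bC$ as a varifold is a rotation of $\bC$.
\end{theorem}

\begin{corollary}[structure of the singular set]\label{sing}
Suppose that $\bC$ is a tangent cone of $M$ at $0$. Near $0$, every point whose density is at least that of $\bC$ has a rotation of $\bC$ as its unique tangent cone. These points lie on a $k$-dimensional $C^1$ submanifold.
\end{corollary}

Several ideas come from earlier work on cylindrical cones. Measuring distance by leaves of the foliation, and the role of the exponent $4/3$, are due to Sz\'ekelyhidi \cite{Sze}. Proposition \ref{match}(ii) is a form of the non-concentration estimates in \cite{Sze,ESz}. Lemma \ref{liouville} is an elementary relative of the Liouville theorems in \cite{Sim21,ESz}. The nonvanishing of the obstruction, here $\beta\ne0$, also underlies \cite{Sze,FTW}. We give our own verification, for which we claim no priority.

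\subsection{Organization of the paper}
In Section \ref{fine} we analyze varifolds trapped between the leaves of parameter $\pm\eps$. They are graphical outside a tube of radius comparable to $\eps^{1/(1+a)}$, and inside the tube they look like a single leaf at each point of the axis. For $p+q=6$, this shows that dilation by the factor $e$ changes the cubic mode $P$ by
\[
-\nabla E(P)+o(\eps^{4/3}).
\]
In Section \ref{proofs} we prove rigidity and the Merle--Zaag alternative, and then solve this recursion. Its solutions decay like $s^{-3}$, where $s=|\log\rho|$. This rate is summable, which forces the cone to stop rotating. In Section \ref{singsec} we prove Corollary \ref{sing}. In the appendix we show that $\beta>0$.

For the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems we refer to \cite{SimGMT}.

\section{Fine analysis near the cylinder}\label{fine}

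\subsection{Basic setup and neutral modes}
Functions on $\bC$ are understood to be defined away from the axis. We fix a unit normal $\nu$. The Jacobi operator is
\[
L=\partial_r^2+\frac{N-1}{r}\partial_r+\frac{\Delta_\Sigma+N-1}{r^2}+\Delta_y .
\]
With $d=N-2a\ge3$, we have
\begin{equation}\label{conj}
r^aL(r^{-a}F)=\mathcal LF:=F_{rr}+\frac{d-1}{r}F_r+\frac{\Delta_\Sigma F}{r^2}+\Delta_yF .
\end{equation}

The link $\Sigma$ is a product of round spheres. The first three eigenvalues $\mu$ of $-\Delta_\Sigma$ are $0$, $N-1$ and $2(N-1)$. Their eigenspaces are spanned by the constants, the components of $\nu$, and the products $x'_ix''_j$, respectively. Let $\kappa(\mu)$ be the larger root of $\kappa(\kappa+N-2)=\mu-(N-1)$. Its first three values are $-a,0,1$.

Given an eigenfunction $\phi$ with eigenvalue $\mu$ and a form $Q(y)$ of degree $j$, there is a unique Jacobi field
\begin{equation}\label{modes}
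r^{\kappa(\mu)}\phi\cdot\big(Q+c_1r^2\Delta Q+c_2r^4\Delta^2Q+\cdots\big).
\end{equation}
It is homogeneous of degree $\kappa(\mu)+j$. These fields span a dense subspace of $L^2(\bC\cap\partial B_1)$. Indeed, exactly as for spherical harmonics, every polynomial in $(r^2,y)$ agrees on the unit sphere with a sum of the polynomials in parentheses in \eqref{modes}; see also \cite{Sim21}.

We fix $\gamma\in(0,1)$ such that $1$ is the only degree in $[1-\gamma,1+\gamma]$. Let $\cN$ be the span of the fields of degree $1$. Those with $\kappa\in\{0,1\}$ span the rotation fields
\[
J_\Omega=\nu\cdot\Omega X,\qquad \Omega\in\mathfrak{so}(n+1).
\]
The value $\kappa=-a$ contributes only if $a=2$, and then gives the fields $J_P$. Let $G\subset \mathrm O(n+1)$ be the stabilizer of $\bC$, and $\mathfrak m$ the orthogonal complement of its Lie algebra. Every $J\in\cN$ is uniquely of the form
\[
J=J_P+J_\Omega,\qquad\Omega\in\mathfrak m,
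\]
where $P=0$ if $p+q\ge7$. The two summands are orthogonal on $\bC\cap\partial B_1$. The function $r^aJ$ extends continuously to the axis, where it equals $P(y)$.

\begin{lemma}[neutral modes]\label{jacobi}
If $LJ=0$ and $r^a|J|\le A|X|^{1+a}\max(|X|^\gamma,|X|^{-\gamma})$, then $J\in\cN$.
\end{lemma}

\begin{proof}
Let $J'$ be a field \eqref{modes} of degree $\lambda$, and put $m(\rho)=\int_{\bC\cap\partial B_1}J(\rho\,\cdot)J'$. Interior estimates give $|\nabla J|=O(r^{-a-1})$ near the axis. Hence the boundary terms in an integration by parts are $O(r^{N-2-2a})$ and vanish in the limit. We obtain
\[
\rho^2m''+(n-1)\rho m'=\lambda(\lambda+n-2)m,
\]
so $m=c\rho^\lambda+c'\rho^{2-n-\lambda}$. Since $|m|\le C\max(\rho^{1+\gamma},\rho^{1-\gamma})$, we have $c'=0$, and $c=0$ unless $\lambda=1$. The lemma follows by density.
\end{proof}

\subsection{The foliation and a Liouville property}
The cones \eqref{pq} are strictly stable and strictly minimizing, see \cite{HS,Law,ES}. By Hardt--Simon \cite{HS}, each side of $C$ is foliated by the dilations of a smooth connected minimal hypersurface $H_\pm$, which is a radial graph. After scaling, $H_\pm$ is outside a compact set the normal graph over $C$ of $\pm r^{-a}(1+o(1))$, with the corresponding asymptotics for derivatives.

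Define $T(x,y)=\pm\lambda^{1+a}$ for $x\in\lambda H_\pm$, and $T=0$ on $\bC$. The function $T$ has the following properties.
\begin{itemize}
\item[(T1)] $T$ is locally Lipschitz and homogeneous of degree $1+a$. The function $|T|$ is $G$-invariant and comparable to $r^a\dist(X,\bC)$.
\item[(T2)] At signed height $u$ over a point of $\bC$ with radius $r$, we have $T=(1+o(1))r^au$ as $u/r\to0$.
\end{itemize}
If $p+q=6$, Lemma \ref{sign} shows that $H_\pm$ is the graph of $\pm(r^{-2}+b_\pm r^{-3}+O(r^{-5}))$, and that
\begin{equation}\label{beta}
\beta:=-(b_++b_-)>0 .
\end{equation}
By scaling, $\{T=t\}$ is then, for large $r$, the graph of
\begin{equation}\label{leaf}
U_t=tr^{-2}+f(t)r^{-3}+O(r^{-5}),\qquad f(\pm t)=\pm b_\pm t^{4/3}\quad(t\ge0).
\end{equation}
This expansion may be differentiated in $r$.

We use two maximum principles for stationary integral $n$-varifolds in $\R^{n+1}$. By Solomon--White \cite{SW}, if the support lies on one side of a smooth connected minimal hypersurface and touches it, then it contains that hypersurface. By Ilmanen \cite{Ilm}, if two supports intersect in a set of zero $\mathcal H^{n-2}$ measure, then they are disjoint.

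\begin{lemma}[Liouville property]\label{liouville}
Let $V$ be a stationary integral $n$-varifold in $\R^{n+1}$ with bounded density ratios. If $T\to t$ on $\spt V$ as $r\to\infty$, uniformly in $y$, then $T\equiv t$ on $\spt V$.
\end{lemma}

\begin{proof}
Suppose that $t^*:=\sup_{\spt V}T>t$. Then $r$ is bounded along a maximizing sequence. After translating in $y$ and passing to a limit, we may assume that the supremum is attained.

If $\spt V$ touches the regular part of $\{T=t^*\}$, then it contains that part, by \cite{SW}. This contradicts $T\to t$. Otherwise $t^*=0$, and $\spt V\cap\bC$ is a nonempty subset of the axis. Since $k\le n-7$, this contradicts \cite{Ilm}. The infimum is treated in the same way.
\end{proof}

\subsection{Graphical radius}
For a varifold $M$ we put
\[
D(M)=\sup_{\spt M\cap B_1}|T| .
\]
By (T1), all $g,g'\in\mathrm O(n+1)$ satisfy
\begin{equation}\label{lip}
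|D(g^{-1}M)-D(g'^{-1}M)|\le C|g-g'| .
\end{equation}

\begin{definition}[admissible sequence]
Let $M_i$ be stationary integral $n$-varifolds in balls that exhaust $\R^{n+1}$, and let $0<\eps_i\to0$. The sequence $(M_i,\eps_i)$ is \emph{admissible} if $M_i\to\bC$ as varifolds and there is a constant $A$ such that, for each $R>0$ and all large $i$,
\[
D(R^{-1}M_i)\le A\eps_i\max(R^\gamma,R^{-\gamma}).
\]
We write $\delta_i=\eps_i^{1/(1+a)}$.
\end{definition}

\begin{lemma}[graphical radius]\label{graph}
Let $(M_i,\eps_i)$ be admissible and let $R\ge1$. There is $K$ such that, for large $i$, the part of $M_i$ in $B_R\cap\{r\ge K\delta_i\}$ is the multiplicity one normal graph over $\bC$ of a function $u_i$ with
\begin{equation}\label{est}
r^j|\nabla^ju_i|\le C_j\eps_ir^{-a},\qquad |Lu_i|\le C\eps_i^2r^{-2a-3}.
\end{equation}
\end{lemma}

\begin{proof}
On bounded subsets of $\spt M_i$, property (T1) gives $\dist(X,\bC)\le C(\delta_i/r)^{1+a}r$. On such sets the density ratios are uniformly bounded, by monotonicity. For $|y_0|\le 2R$ let
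\[
W_\rho=\{\rho\le r\le2\rho,\ |y-y_0|\le\rho\}.
\]
We claim that, for $K$ large and $K\delta_i\le\rho\le 2R$, if $M_i$ is a multiplicity one graph with gradient at most $1/10$ in $W_\rho$, then the same is true in $W_{\rho/2}$.

Otherwise, take counterexamples with $K\to\infty$ and rescale them by $\rho^{-1}$ about $(0,y_0)$. A subsequence converges to a stationary integral varifold supported in $\bC$. The regular part of $\bC$ is connected, so by the constancy theorem the limit is an integer multiple of $\bC$. The hypothesis in $W_\rho$ shows that this multiple is one. Allard's theorem now gives a contradiction.

Since $M_i\to\bC$, we can start at $\rho=2R$ and iterate the claim. We get $|u_i|\le C\eps_ir^{-a}$, and the derivative bounds follow from interior estimates at scale $r$. The last bound holds because $Lu_i$ equals the terms of order at least two in the minimal surface equation.
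\end{proof}

After passing to a subsequence, $u_i/\eps_i$ converges smoothly on compact sets away from the axis. By (T2) and Lemma \ref{jacobi}, the limit is some $J=J_P+J_\Omega\in\cN$. We call $J$ the \emph{limit field} of the sequence.

Next, let $\Omega_i\in\mathfrak{so}(n+1)$ with $|\Omega_i|\le C\eps_i$. By \eqref{lip}, the sequence $(\exp(-\Omega_i)M_i,\eps_i)$ is admissible too. After increasing $K$, its graph functions satisfy
\begin{equation}\label{rot}
u_i'=u_i-J_{\Omega_i}+O(\eps_i^2r^{-a-1})\qquad\text{in }B_R\cap\{r\ge K\delta_i\}.
\end{equation}
To see this, note that the rotation moves a point of $M_i$, and its projection to $\bC$, by $O(\eps_i)$. The signed distance to $\bC$ has Hessian $O(r^{-1})$, so it changes by $-J_{\Omega_i}+O(\eps_i^2r^{-1})$. Moving the projection costs $C\eps_i|\nabla u_i'|\le C\eps_i^2r^{-a-1}$.

\subsection{Matching with the leaves}

\begin{proposition}[matching]\label{match}
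Let $(M_i,\eps_i)$ be admissible, with limit field $J=J_P+J_\Omega$.
\begin{itemize}
\item[(i)] If $y_i\to y_0$, then every subsequential limit of $\delta_i^{-1}(M_i-(0,y_i))$ is supported in $\{T=P(y_0)\}$. On $\{r>K\}$, the rescaled graph functions converge smoothly to the graph function of this leaf.
\item[(ii)] For every $R>0$, we have $\eps_i^{-1}D(R^{-1}M_i)\to\sup_{\bC\cap B_1}r^a|J|$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $F_i=r^au_i/\eps_i$. By \eqref{conj} and \eqref{est}, on bounded sets with $r\ge K\delta_i$ we have
\[
|F_i|\le C,\qquad|\mathcal LF_i|\le C\delta_i^{1+a}r^{-a-3}\le C\delta_i^{1/2}r^{-5/2}.
\]
Given $\eta\in(0,1)$, choose $\rho\in(0,1)$ such that $|r^aJ-P(y_0)|\le\eta/2$ whenever $r\le\rho$ and $|y-y_0|\le\rho$. On the domain $\{K\delta_i\le r\le\eta\rho,\ |y-y_0|\le\rho\}$ in $\bC$, consider the barrier
\[
\Psi=\eta+C_1\Big(\frac{\delta_i}{r}\Big)^{1/2}+\frac{C_1}{\rho^2}\Big(|y-y_0|^2+\frac kd(\eta^2\rho^2-r^2)\Big).
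\]
The last term is annihilated by $\mathcal L$. Since $d\ge3$, we have $\mathcal Lr^{-1/2}\le-\frac14r^{-5/2}$.

Choose $C_1$ large, independently of $\eta$ and $\rho$. Then $\mathcal L\Psi\le-|\mathcal LF_i|$, and $|F_i-P(y_0)|\le\Psi$ on the boundary pieces $\{r=K\delta_i\}$ and $\{|y-y_0|=\rho\}$. On $\{r=\eta\rho\}$ the same inequality holds for large $i$, because $F_i\to r^aJ$ there. By the maximum principle it holds in the whole domain. Since $\eta$ is arbitrary, we conclude that
\begin{equation}\label{inter}
|F_i(X_i)-P(y_0)|\le C_1\big(\delta_i/r(X_i)\big)^{1/2}+o(1)
\end{equation}
whenever $X_i\in\bC$, $X_i\to(0,y_0)$ and $r(X_i)\ge K\delta_i$.

Let $V$ be a limit as in (i). It has bounded density ratios. On $\{r>K\}$ it is the graph of a function $u_\infty$, and the convergence is smooth by \eqref{est}. By \eqref{inter},
\[
|r^au_\infty-P(y_0)|\le C_1r^{-1/2}\qquad\text{for all }y.
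\]
Now (T2) and Lemma \ref{liouville} give $T\equiv P(y_0)$ on $\spt V$. This proves (i).

For (ii), it suffices to show that
\[
T(X_i)/\eps_i\to(r^aJ)(X)\qquad\text{whenever }X_i\in\spt M_i,\ X_i\to X .
\]
Indeed, every point of $\bC$ is such a limit, and $r^aJ$ is continuous and homogeneous of degree $1+a$. If $X$ is not on the axis, the convergence follows from (T2). If $X$ is on the axis, we pass to a subsequence and distinguish two cases. If $r(X_i)/\delta_i\to\infty$, we use \eqref{inter} and (T2). If $r(X_i)/\delta_i$ is bounded, we use (i) with $y_i=y(X_i)$.
\end{proof}

\begin{corollary}[nonvanishing of the cubic mode]\label{nonzero}
Suppose in addition that $\eps_i\le D(g^{-1}M_i)$ for all $g\in\mathrm O(n+1)$. Then $p+q=6$ and $\sup_{\bC\cap B_1}r^2|J_P|\ge1$.
\end{corollary}

\begin{proof}
By \eqref{rot}, the sequence $\exp(-\eps_i\Omega)M_i$ has limit field $J_P$. Apply Proposition \ref{match}(ii) to it.
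\end{proof}

\subsection{Evolution expansion}
In this subsection $p+q=6$, so $a=2$, $n=k+7$ and $\eps_i=\delta_i^3$. We equip $\cN$ with the inner product $|\Sigma|^{-1}\int_{\bC\cap\partial B_1}JJ'$. Fix $\zeta\in C_c^\infty((\frac12,1))$ with $\int\zeta(\rho)\rho^{n+1}d\rho=1$. For an admissible sequence, define the neutral projection $\Pi(M_i)\in\cN$ by
\[
\langle\Pi(M_i),J'\rangle=\frac1{|\Sigma|}\int_{\bC\cap\{r\ge\eps_i^{1/4}\}}u_i\,J'\,\zeta(|X|)\qquad(J'\in\cN).
\]
By dominated convergence, $\Pi(M_i)/\eps_i$ converges to the limit field. Since
\begin{equation}\label{trunc}
\int_0^{C\eps_i^{1/4}}\eps_i\,r^{-2}r^{-2}\,r^6\,dr=O(\eps_i^{7/4}),
\end{equation}
replacing $\eps_i$ by a comparable number changes $\Pi(M_i)$ only by $O(\eps_i^{7/4})$. Below, $eM$ denotes the dilation of $M$ by the factor $e$.

\begin{proposition}[evolution expansion]\label{evol}
Let $(M_i,\eps_i)$ be admissible, let $|\Omega_i|\le C\eps_i$, and let $J_{P_i}$ be the cubic part of $\Pi(M_i)$. Then
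\[
\Pi\big(\exp(-\Omega_i)\,eM_i\big)=\Pi(M_i)-J_{\Omega_i}-J_{\nabla E(P_i)}+o(\eps_i^{4/3}).
\]
\end{proposition}

\begin{proof}
By \eqref{rot} and \eqref{trunc}, the rotation contributes $-J_{\Omega_i}+O(\eps_i^{7/4})$. So we may assume $\Omega_i=0$. We may also pass to a subsequence with a limit field, so that $P_i/\eps_i\to P$.

\textbf{Step 1: the flux.}
Take $K$ from Lemma \ref{graph} with $R=2$. Fix a smooth cutoff $\chi$ that vanishes on $[0,2K]$ and equals $1$ on $[3K,\infty)$. Put $w_i=\chi(r/\delta_i)u_i$. By \eqref{est},
\begin{equation}\label{Lw}
|Lw_i|\le C\eps_i^2(r+\delta_i)^{-7}.
\end{equation}
Let $J'=J_Q+J_{\Omega'}\in\cN$. We claim that, for $0<\sigma\le1$,
\begin{equation}\label{flux}
\eps_i^{-4/3}\int_{\bC\cap B_\sigma}J'\,Lw_i\ \longrightarrow\ -|\Sigma|\int_{|y|<\sigma}f(P(y))Q(y)\,dy .
\end{equation}
For each $y$, let $\tilde w_{i,y}(X)=\delta_i^{-1}w_i((0,y)+\delta_iX)$. After the substitution $x\mapsto\delta_ix$, the left side of \eqref{flux} becomes
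\[
\int_{|y|<\sigma}\ \int_{x\in C,\ |(\delta_ix,y)|<\sigma}\delta_i^2J'(\delta_ix,y)\,(L\tilde w_{i,y})(x,0)\,dx\,dy .
\]
By \eqref{Lw}, the integrand is bounded by a multiple of $|x|^{-2}(1+|x|)^{-7}$, which is integrable on the $7$-dimensional cone $C$. We have $\delta_i^2J'(\delta_ix,y)\to|x|^{-2}Q(y)$. By Proposition \ref{match}(i), $\tilde w_{i,y}\to\chi U_t$ smoothly, where $t=P(y)$. Finally, \eqref{conj} with $d=3$ and \eqref{leaf} give
\[
\int_Cr^{-2}L(\chi U_t)=|\Sigma|\int_0^\infty\big(r^2(r^2\chi U_t)'\big)'\,dr=-|\Sigma|f(t).
\]
Dominated convergence proves \eqref{flux}, and shows that its left side is bounded uniformly in $i$ and $\sigma$.

\textbf{Step 2: Green's formula.}
Put
\[
m_i(\sigma)=\frac1{\sigma|\Sigma|}\int_{\bC\cap\partial B_1}w_i(\sigma\,\cdot)\,J' .
\]
Since $w_i$ vanishes near the axis and $J'$ is a Jacobi field of degree one,
\[
\sigma^{n+1}m_i'(\sigma)=\frac1{|\Sigma|}\int_{\bC\cap B_\sigma}J'\,Lw_i .
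\]
The function $f(P)Q$ is homogeneous of degree $7$, and $n=k+7$. Moreover, $P$ and $Q$ are odd, so only the odd part $-\frac\beta2|t|^{1/3}t$ of $f$ contributes. Therefore \eqref{flux} gives
\[
\eps_i^{-4/3}\sigma m_i'(\sigma)\to\frac{\beta}{2(k+7)}\int_{S^{k-1}}|P|^{1/3}PQ=\langle\nabla E(P),Q\rangle .
\]
On the other hand, by \eqref{trunc},
\[
\langle\Pi(eM_i)-\Pi(M_i),J'\rangle=\int\big(m_i(\rho/e)-m_i(\rho)\big)\zeta(\rho)\rho^{n+1}d\rho+O(\eps_i^{7/4}).
\]
The right side equals $-\eps_i^{4/3}\langle\nabla E(P),Q\rangle+o(\eps_i^{4/3})$. Since $\nabla E$ is continuous and homogeneous of degree $4/3$, the proposition follows.
\end{proof}

Note that the zeros of $P$ required no special treatment. At those points the leaf in Proposition \ref{match}(i) is $\bC$ itself, and the flux is zero.

\section{Proof of the uniqueness and quantization theorems}\label{proofs}

Let $\cO$ be the set of rotations $g\bC$, $g\in\mathrm O(n+1)$.

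\subsection{Rigidity of the cylinder}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that $M_i\to\bC$ are stationary integral cones that do not belong to $\cO$. The supports converge locally in Hausdorff distance, so $\eps_i:=\min_gD(g^{-1}M_i)\to0$. By the constancy theorem, $\eps_i>0$ for large $i$. Rotate $M_i$ so that $D(M_i)=\eps_i$. Then still $M_i\to\bC$, and $(M_i,\eps_i)$ is admissible by homogeneity.

By Corollary \ref{nonzero}, $p+q=6$ and the limit field has a cubic part $P\ne0$. Since $eM_i=M_i$, Proposition \ref{evol} gives $\nabla E(P)=0$. This contradicts $\langle\nabla E(P),P\rangle=\frac73E(P)>0$.
\end{proof}

\subsection{The Merle--Zaag alternative}\label{MZsec}
Suppose that $\bC$ is a tangent cone of $M$ at $0$, and put $M_s=e^sM$. The set of tangent cones is the limit set of the curve $s\mapsto M_s$, so it is compact and connected. By Theorem \ref{rigid}, its intersection with $\cO$ is relatively open and closed. Hence all tangent cones belong to $\cO$.

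From now on $s$ is an integer. Let
\[
\eps(s)=\min_gD(g^{-1}M_s),
\]
and let $g_s$ be a minimizer. Then $\eps(s)\to0$ and $g_s^{-1}M_s\to\bC$. We are free to multiply $g_s$ on the right by elements of $G$. Doing so inductively, we can arrange for large $s$ that
\begin{equation}\label{chain}
g_{s+1}=g_s\exp(\Xi_s),\qquad\Xi_s\in\mathfrak m,\qquad|\Xi_s|\le C(\eps(s)+\eps(s+1)).
\end{equation}
Indeed, the cones $g_s\bC$ and $g_{s+1}\bC$ are close, so such a representation exists with $\Xi_s$ small. Fix a compact set $W$ with nonempty interior in the regular part of $\bC\cap B_{1/4}$. By Allard's theorem, $M_s$ is a graph over $g_sW$. By (T1), every point of $g_sW$ is therefore within $C(\eps(s)+\eps(s+1))$ of $g_{s+1}\bC$. This distance is $|J_{\Xi_s}|+O(|\Xi_s|^2)$, and $\sup_W|J_\Xi|\ge c|\Xi|$ for $\Xi\in\mathfrak m$. This proves \eqref{chain}. After rescaling $M$, we assume that \eqref{chain} holds for all $s\ge0$.

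We call $s\ge0$ \emph{slow} if $\eps(s)>0$ and
\[
\eps(\sigma)\le e^{\gamma|\sigma-s|}\eps(s)\qquad\text{for all integers }\sigma\ge0 .
\]
For slow $s$, \eqref{lip} and \eqref{chain} give $D(g_s^{-1}M_\sigma)\le Ce^{\gamma|\sigma-s|}\eps(s)$. Thus, along any sequence of slow $s\to\infty$,
\begin{equation}\label{adm}
(g_s^{-1}M_s,\eps(s))\ \text{is admissible and satisfies the hypothesis of Corollary \ref{nonzero}.}
\end{equation}

\begin{proposition}[Merle--Zaag alternative]\label{MZ}
There are $s_*$ and $C$ such that:
\begin{itemize}
\item[(i)] if $s\ge s_*$ is slow, then $p+q=6$, $\eps(s\pm1)>e^{-\gamma}\eps(s)$, and $s+1$ is slow;
\item[(ii)] if $s\ge s_*$ is not slow, then $\eps(s)\le Ce^{-\gamma s}$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a sequence of slow $s\to\infty$. By \eqref{adm} and Corollary \ref{nonzero}, $p+q=6$. By \eqref{chain}, the sequence $(g_{s\pm1}^{-1}M_s,\eps(s))$ is admissible too. Apply Proposition \ref{match}(ii) to it, with $R=1$ and with $R=e^{\mp1}$. The two limits agree, so
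\[
\eps(s\pm1)=D(g_{s\pm1}^{-1}M_{s\pm1})=D(g_{s\pm1}^{-1}M_s)+o(\eps(s))\ge(1-o(1))\eps(s).
\]
Hence there is $s_*\ge1$ for which the first two assertions in (i) hold.

If $\eps\equiv0$, there is nothing more to prove. Otherwise, given $s\ge s_*$, let $\sigma$ maximize $e^{-\gamma|\sigma-s|}\eps(\sigma)$. By the triangle inequality, $\sigma$ is slow. If $\sigma\ge s_*$ and $\sigma\ne s$, then moving $\sigma$ one step towards $s$ increases this quantity, which is impossible. So either $s$ is slow, or $\sigma<s_*$ and $\eps(s)\le e^{-\gamma(s-\sigma)}\eps(\sigma)$. This proves (ii).

Finally, if $s\ge s_*$ is slow, then every $\sigma<s_*$ satisfies
\[
e^{-\gamma(s+1-\sigma)}\eps(\sigma)\le e^{-\gamma}\eps(s)<\eps(s+1).
\]
So the maximizer for $s+1$ is not below $s_*$, and $s+1$ is slow.
\end{proof}

\subsection{Quantized asymptotics of the spectral system}

\begin{proof}[Proof of Theorems \ref{unique} and \ref{quant}]
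We first treat tangent cones at $0$.

\textbf{Step 1: power decay.}
If no $s\ge s_*$ is slow, then $\eps(s)\le Ce^{-\gamma s}$. By \eqref{chain}, $g_s$ converges at the same rate to some $g_\infty$. So $g_\infty\bC$ is the only tangent cone, and it equals $\bC$. By \eqref{lip} and (T1), $\mathcal E(\rho)=O(\rho^\gamma)$.

\textbf{Step 2: the spectral system.}
Otherwise $p+q=6$, and all large $s$ are slow. Write
\[
\Pi(g_s^{-1}M_s)=J_{P_s}+J_{\Omega_s},\qquad\Omega_s\in\mathfrak m .
\]
By \eqref{adm} and Corollary \ref{nonzero}, for large $s$ we have
\[
c\,\eps(s)\le|P_s|\le C\eps(s),\qquad|\Omega_s|\le C\eps(s).
\]
Since $g_{s+1}^{-1}M_{s+1}=\exp(-\Xi_s)\,e\,g_s^{-1}M_s$, Proposition \ref{evol} gives
\begin{align}
P_{s+1}&=P_s-\nabla E(P_s)+o(|P_s|^{4/3}),\label{odeP}\\
\Omega_{s+1}&=\Omega_s-\Xi_s+o(|P_s|^{4/3}).\label{odeO}
\end{align}
The quantity $\langle\nabla E(P),P\rangle=\frac73E(P)$ is comparable to $|P|^{7/3}$. Thus \eqref{odeP} implies
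\begin{equation}\label{incr}
c\le|P_{s+1}|^{-1/3}-|P_s|^{-1/3}\le C
\end{equation}
for large $s$. It follows that $|P_s|$ and $\eps(s)$ are comparable to $s^{-3}$. In particular $\sum_s\eps(s)<\infty$, so $g_s$ converges by \eqref{chain}. This proves that the tangent cone at $0$ is unique.

\textbf{Step 3: the rotation is of lower order.}
The limit of $g_s$ lies in $G$. Multiplying all $g_s$ on the right by its inverse, we may assume that it is the identity. Put $\tilde g_s=g_s\exp(\Omega_s)$. By \eqref{chain} and \eqref{odeO},
\[
|\tilde g_{s+1}-\tilde g_s|=o(s^{-4})+O(s^{-6}).
\]
Summing gives $|\tilde g_s-I|=o(s^{-3})$. Hence $(M_s,s^{-3})$ is admissible. By \eqref{rot}, its limit fields are exactly the fields $J_Q$, where $Q$ is a limit point of
\[
Q_s:=s^3P_s .
\]
These limit points form a compact set that does not contain $0$. Proposition \ref{match}(ii) then shows that $\mathcal E(\rho)$ is comparable to $|\log\rho|^{-3}$. Since the limit fields are homogeneous, the scales between $e^{-s-1}$ and $e^{-s}$ produce no further limits.

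\textbf{Step 4: quantization.}
Let $\Phi(Q)=E(Q)-\frac32|Q|^2$. By \eqref{odeP},
\[
Q_{s+1}-Q_s=-\frac{\nabla\Phi(Q_s)+o(1)}{s},\qquad
\Phi(Q_{s+1})-\Phi(Q_s)=-\frac{|\nabla\Phi(Q_s)|^2+o(1)}{s}.
\]
Up to a constant factor, $E(Q)$ is the volume of the semialgebraic set
\[
\{(y,t):|y|\le1,\ 0\le t\le|Q(y)|^{7/3}\}.
\]
By \cite{CLR}, such a volume is a function of the parameters that is definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. A definable $C^1$ function has finitely many critical values \cite{DM}, so the same is true of $\Phi$.

For large $s$, the sequence $\Phi(Q_s)$ decreases whenever it lies in a given compact interval of regular values. Its increments tend to zero, so it cannot cross such an interval upwards. Hence $\Phi(Q_s)$ converges.

Suppose that $Q_{s_i}\to Q$ with $\nabla\Phi(Q)\ne0$. For a small fixed $\theta>0$, the points $Q_s$ with $s_i\le s\le(1+\theta)s_i$ stay close to $Q$. Along them $\Phi$ drops by an amount bounded below independently of $i$, which contradicts convergence. So every limit point satisfies $\nabla E(Q)=3Q$. Pairing this equation with $Q$ gives $\Phi(Q)=-\frac3{14}|Q|^2$. Therefore all limit points have the same norm, which belongs to a finite set.

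If $k=1$ and $Q=cy^3$, then $|Q|^2=\frac\pi{32}c^2$ and $E(Q)=\frac{3\beta}{56}|c|^{7/3}$. The nonzero critical points are $c=\pm(3\pi/4\beta)^3$. Since $Q_{s+1}-Q_s\to0$, the sequence converges to one of them.

\textbf{Step 5: tangent cones at infinity.}
Now put $M_s=e^{-s}M$. Section \ref{MZsec} applies with the same proofs, since it treats the two directions of $s$ symmetrically. Suppose that all large $s$ are slow. Since $M_s=eM_{s+1}$, Proposition \ref{evol} now gives
\[
P_s=P_{s+1}-\nabla E(P_{s+1})+o(|P_{s+1}|^{4/3}).
\]
Thus $|P_{s+1}|>|P_s|>0$ for large $s$, contradicting $P_s\to0$. Hence $\eps(s)\le Ce^{-\gamma s}$, and we conclude as in Step 1.
\end{proof}

\section{Structure of the singular set}\label{singsec}

\begin{proof}[Proof of Corollary \ref{sing}]
Let $\Theta$ be the density of $\bC$ at the origin. Let $S$ be the compact set of points of $\overline B_{r_0}$ where $M$ has density at least $\Theta$. Put $M_{X,s}=e^s(M-X)$, with $s$ real. We use the following consequence of monotonicity:
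\begin{itemize}
\item[$(*)$] if $X_i\in S$ converge to a point of density $\Theta$ and $s_i\to\infty$, then every subsequential limit of $M_{X_i,s_i}$ has constant density ratio $\Theta$ about the origin, and hence is a cone.
\end{itemize}
Fix a metric for varifold convergence. By Theorem \ref{rigid}, there is $\theta>0$ such that every stationary integral cone within distance $\theta$ of $\cO$ belongs to $\cO$. Choose $s_0$ such that $\dist(M_{0,s},\cO)\le\theta/2$ for $s\ge s_0$.

We claim that, if $r_0$ is small, then $\dist(M_{X,s},\cO)<\theta$ for all $X\in S$ and $s\ge s_0$. Otherwise there are points $X_i\to0$ of density at least $\Theta$ and first times $s_i\ge s_0$ at which the distance equals $\theta$. By continuity, $s_i\to\infty$. Then $(*)$ produces a cone at distance $\theta$ from $\cO$, a contradiction.

So all tangent cones at points of $S$ belong to $\cO$, and they are unique by Theorem \ref{unique}. In particular, every point of $S$ has density $\Theta$. Using $(*)$ again, we see that $\dist(M_{X,s},\cO)\to0$ as $s\to\infty$, uniformly for $X\in S$.

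The compactness arguments of Section \ref{proofs} therefore apply to sequences $(X_i,s_i)$ with $X_i\in S$ and $s_i\to\infty$. Hence \eqref{chain}, Proposition \ref{MZ} and \eqref{incr} hold with constants and thresholds independent of $X\in S$. Let $\eps_X(s)$ and $g_{X,s}$ be the quantities centered at $X$. Up to and including the first slow integer $s\ge s_*$, Proposition \ref{MZ} gives $\eps_X(s)\le Ce^{-\gamma s}$. From then on \eqref{incr} applies. Consequently,
\[
\eps_X(s)\le Cs^{-3},\qquad|g_{X,s}-g_{X,\infty}|\le Cs^{-2}\qquad(X\in S).
\]
Thus $M_{X,s}$ converges to the tangent cone at $X$ uniformly on $S$. It follows that the axis $L_X$ of this cone depends continuously on $X\in S$.

By Allard's theorem, points of $M_{X,s}$ of density $\Theta>1$ in a fixed ball must approach $L_X$ as $s\to\infty$, uniformly in $X$. Hence
\[
\dist(X'-X,L_X)=o(|X'-X|)\qquad\text{uniformly for }X,X'\in S .
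\]
Near $0$, the set $S$ is therefore a graph over a closed subset of $L_0$, and the planes $L_X$ define a $C^1$ Whitney jet for this graph. Whitney's extension theorem \cite{Whi} completes the proof.
\end{proof}

\appendix
\section{The second coefficient of the leaves}

\begin{lemma}\label{sign}
Let $(p,q)\in\{(3,3),(2,4),(4,2)\}$. After scaling, the leaf on the side $\{q|x'|^2>p|x''|^2\}$ is, for large $r$, a normal graph over $C_{p,q}$ of height
\[
r^{-2}+b_{p,q}r^{-3}+O(r^{-5}),
\]
and this expansion may be differentiated. Moreover,
\[
b_{3,3}<0\qquad\text{and}\qquad b_{2,4}+b_{4,2}<0 .
\]
\end{lemma}

The leaf on the other side is obtained by exchanging $p$ and $q$, so the lemma gives \eqref{beta}.

\begin{proof}
\textbf{Step 1: the equation.}
By uniqueness of the foliation, the leaf is invariant under $\mathrm O(p+1)\times\mathrm O(q+1)$. Write $(|x'|,|x''|)=r(\cos\theta,\sin\theta)$, where $0\le\theta<\theta_0=\arctan\sqrt{q/p}$. Put
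\[
v=\frac{d\theta}{d\log r},\qquad h=q\cot\theta-p\tan\theta .
\]
The minimal surface equation is
\[
\frac{dv}{d\theta}=(1+v^2)\Big(\frac hv-7\Big).
\]
Smoothness at $\theta=0$ gives $\theta v\to(q+1)/7$. As $\theta$ increases from $0$ to $\theta_0$, the function $h$ decreases from $\infty$ to $0$, with $-dh/d\theta=12+2h\cot2\theta$.

We use $h$ as the independent variable, and set
\[
m=\frac{4v}{h},\qquad\lambda=\frac{1+m^2h^2/16}{1+(h/6)\cot2\theta},\qquad I=\frac{m-1}{(4-3m)^{4/3}h^{1/3}}.
\]
Then $m\to4(q+1)/(7q)$ as $h\to\infty$. As long as $0<m<4/3$,
\begin{equation}\label{odem}
h\frac{dm}{dh}=\frac{\lambda(7m-4)}{3m}-m,\qquad
\frac{dI}{dh}=\frac{(\lambda-1)(7m-4)}{3(4-3m)^{7/3}h^{4/3}} .
\end{equation}
We follow the solution as $h$ decreases. At $m=4/7$ we have $dm/dh<0$, so $m>4/7$ throughout.

We show below that $m<41/40$ in all three cases. Granting this, $v\to0$ as $h\to0$. In the variable $\log r$, the pair $(\theta_0-\theta,v)$ solves an analytic system whose linearization at the origin has the nonresonant eigenvalues $-3$ and $-4$. By Poincar\'e's linearization theorem,
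\[
\theta_0-\theta=Ar^{-3}+Br^{-4}+O(r^{-6}),
\]
with the corresponding expansions for derivatives. If $A=0$, then $m\to4/3$, which is excluded. So we can scale to make $A=1$. This gives the stated expansion with $b_{p,q}=B$. Since $h=12(\theta_0-\theta)+O((\theta_0-\theta)^2)$, we also get
\[
I(0+)=4\cdot12^{-4/3}\,b_{p,q}.
\]
It remains to bound $m$ and $I(0+)$.

\textbf{Step 2: the case $q=3$.}
Here $\cot2\theta=h/6$, so $\lambda>1$ exactly when $m>2/3$. Initially $m=16/21$, and at $m=2/3$ we have $dm/dh<0$. So $m>2/3$ throughout, and $I$ is increasing in $h$. Since $I<0$ for large $h$, we get $m<1$ and $I(0+)<0$.

\textbf{Step 3: the case $q=4$.}
Let $Z=\sqrt{h^2+32}$. Then $\cot2\theta=(3h-Z)/16$. At $m=5/6$, the inequality $dm/dh>0$ is equivalent to $\lambda>25/22$, that is, to
\[
100h^2+150hZ>1728 .
\]
This holds for $h\ge5/3$. Initially $m=5/7$, so $m<5/6$ for $h\ge5/3$. For $h\le5/3$ we have $3h<Z$, hence $\lambda>1$, and $I$ is increasing in $h$. Therefore $m<1$ throughout, and
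\begin{equation}\label{Iminus}
I(0+)\le I(5/3)<-\tfrac16\big(\tfrac32\big)^{-4/3}\big(\tfrac53\big)^{-1/3}=-\tfrac19\big(\tfrac25\big)^{1/3}<-0.08 .
\end{equation}

\textbf{Step 4: the case $q=2$.}
Now $\cot2\theta=(3h+Z)/16$. In the variable $\sigma=2\tan^2\theta\in(0,1)$ we have $h^2=8(1-\sigma)^2/\sigma$, and the equation for $m$ becomes
\[
2\sigma(1-\sigma)(2+\sigma)\,m\frac{dm}{d\sigma}=(1+\sigma)(2+\sigma)m^2-\big(2\sigma+m^2(1-\sigma)^2\big)(7m-4).
\]
We claim that $m<\bar m:=(31+6\sigma)/36$ for $\sigma\le5/6$. This is true initially, since $6/7<31/36$.

Substitute $m=\bar m$ and $dm/d\sigma=1/6$, and write $\sigma=(5-z)/6$ with $0\le z\le5$. The right side minus the left side, multiplied by $36^4$, equals
\[
-33696+12600z+z^2\big(-30816+7927z-490z^2+7z^3\big).
\]
The cubic in parentheses is increasing on $[0,5]$, and equals $-2556$ at $z=5$. The quadratic $-33696+12600z-2556z^2$ has negative discriminant. So the whole expression is negative, and $m$ cannot reach $\bar m$ from below. This proves the claim. In particular,
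\[
m<1\qquad\text{for }h\ge h_0:=\sqrt{4/15}.
\]

For $h\le h_0$, consider values of $h$ at which $1\le m\le41/40$. There
\[
1-\lambda\le\frac{h(Z-3h)}{96}\le\frac{\sqrt{32}}{96}\,h,\qquad
\frac{7m-4}{3(4-3m)^{7/3}}\le1.27 .
\]
By \eqref{odem}, $dI/dh\ge-\frac3{40}h^{-1/3}$ at these values. Also $I\le0$ wherever $m\le1$. So, as long as $m\le41/40$,
\[
I(h)\le\tfrac9{80}\big(h_0^{2/3}-h^{2/3}\big),
\]
and consequently
\[
m-1\le\tfrac9{80}h^{1/3}\big(h_0^{2/3}-h^{2/3}\big)\le\tfrac9{80}\cdot\tfrac2{3\sqrt3}\,h_0<0.023 .
\]
Thus $m$ never reaches $41/40$, and
\[
I(0+)\le\tfrac9{80}\big(\tfrac4{15}\big)^{1/3}<0.073 .
\]
Together with \eqref{Iminus}, this gives $b_{2,4}+b_{4,2}<0$.
\end{proof}

\begin{thebibliography}{SimGMT}

\bibitem[AA]{AA} W.~K. Allard and F.~J. Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

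\bibitem[BDG]{BDG} E.~Bombieri, E.~De Giorgi and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

\bibitem[CLR]{CLR} G.~Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000), 884--888.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem[DH]{DH} W.~Du and R.~Haslhofer, \emph{Hearing the shape of ancient noncollapsed flows in $\R^4$}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[DZ]{DZ} W.~Du and J.~Zhu, \emph{Spectral quantization for ancient asymptotically cylindrical flows}, arXiv preprint, November 2022.

\bibitem[ES]{ES} N.~Edelen and L.~Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. 198 (2023).

\bibitem[ESz]{ESz} N.~Edelen and G.~Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, Comm. Pure Appl. Math. 77 (2024).

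\bibitem[FH]{FH} H.~Fang and Y.~Han, \emph{Uniqueness of tangent flows in mean curvature flow (II): cylinders over smooth minimal cones}, arXiv:2611.36928.

\bibitem[FTW]{FTW} B.~Firester, R.~Tsiamis and Y.~Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, arXiv preprint.

\bibitem[HS]{HS} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem[Ilm]{Ilm} T.~Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem[Law]{Law} G.~R. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no.~446.

\bibitem[MZ]{MZ} F.~Merle and H.~Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998), 139--196.

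\bibitem[Sim83]{Sim83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem[SimGMT]{SimGMT} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Sim93]{Sim93} L.~Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem[Sim94]{Sim94} L.~Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994), 1--33.

\bibitem[Sim21]{Sim21} L.~Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inveniendi Analytica (2021).

\bibitem[SW]{SW} B.~Solomon and B.~White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

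\bibitem[Sze]{Sze} G.~Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

\bibitem[Whi]{Whi} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}
\end{document}
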